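\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[letterpaper,textwidth=6.35in,textheight=9.25in,centering]{geometry}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Disc}{\mathbb D}
\newcommand{\D}{\mathcal D}
\newcommand{\Dk}{\mathcal D_\kappa}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\dd}{\,d\sigma}
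\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\spn}{span}
\setlist[enumerate]{leftmargin=*,label=\textup{(\arabic*)},itemsep=3pt}
\allowdisplaybreaks[2]

\title[Chang--Marshall inequality for orthonormal systems]{Sharp Chang--Marshall inequality for orthonormal systems and its application to the number of Benjamin--Ono solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we find the best constant and all extremals in the Chang--Marshall inequality for orthonormal systems. If $f_1,\ldots,f_N$ vanish at the origin and are orthonormal for the Dirichlet integral, then the mean of $\exp(\sum\abs{f_j}^2)$ over the circle is at most $\exp(1+\frac12+\cdots+\frac1N)$. The case $N=1$ is the Andreev--Matheson conjecture, recently proved by Frank and Ivanisvili. We first derive a moment identity for the eigenfunctions of a Toeplitz form on the Dirichlet space. We then combine it with the backward shift summation identity on the Hardy space, following an idea of Chen and Lu. This yields an exact sum rule, which expresses the entropy of a measure as a sum of nonnegative eigenvalue shifts. The sharp inequality follows by duality, and the same identities classify all its critical points. As an application, we obtain explicit two-sided bounds for the number of solitons generated by a nonnegative potential in the Benjamin--Ono equation. The two bounds coincide for every Lorentzian potential.
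\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The Lebedev--Milin and Chang--Marshall inequalities}
Our aim is to solve the best constant problem for the Chang--Marshall inequality with an arbitrary number of orthonormal functions, and to apply the resulting identities to eigenvalue counting. We first review what is known for one function.

Let $\Disc$ be the unit disc, $\T=\partial\Disc$, and $d\sigma=d\theta/2\pi$. For a holomorphic function $f=\sum_{k\geq0}\hat f(k)z^k$ on $\Disc$, put
\[
\Rcal(f)=\frac1\pi\int_{\Disc}\abs{f'}^2\,dx\,dy=\sum_{k\geq1}k\abs{\hat f(k)}^2 .
\]
The Dirichlet space $\D$ consists of those $f$ with $\Rcal(f)<\infty$. We identify its elements with their boundary values. The subspace $z\D$ of functions vanishing at the origin is a Hilbert space with norm $\Rcal(f)^{1/2}$. Integrals against $d\sigma$ are always taken over $\T$.

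The analogue of the Moser--Onofri inequality in this setting is the Lebedev--Milin inequality; see \cite[Chapter~5]{Duren}.

\begin{theoremA}
For every $f\in z\D$,
\[
\log\int e^{2\Rea f}\dd\leq\Rcal(f).
\]
Equality holds if and only if $f(z)=-\log(1-\bar az)$ for some $a\in\Disc$.
\end{theoremA}

A distribution estimate of Beurling \cite{Beurling} shows that $\int e^{\alpha\abs f^2}\dd$ is bounded on the unit ball of $z\D$ when $\alpha<1$. This fails when $\alpha>1$. Moser asked about the critical exponent, and Chang and Marshall \cite{CM} answered his question. Another proof is in \cite{Marshall}.

\begin{theoremB}
There is a constant $C$ such that $\int e^{\abs f^2}\dd\leq C$ for every $f\in z\D$ with $\Rcal(f)\leq1$.
\end{theoremB}

Andreev and Matheson \cite{AM} conjectured that $f(z)=z$ is extremal; see also Matheson and Pruss \cite{MP}. Frank and Ivanisvili \cite{FI} recently proved this conjecture and identified all maximizers. They also obtained a refinement that depends on $\Rcal(f)$ and on the order of vanishing of $f$.

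\begin{theoremC}
The best constant in Theorem~B is $C=e$.
\end{theoremC}

Lieb \cite{Lieb} showed that Sobolev inequalities extend to systems of functions that are orthonormal in the energy norm, with constants much smaller than those given by the triangle inequality. Exponential inequalities for orthonormal families in the plane were recently studied by Nguyen and Tran \cite{NT}. For Theorem~B, the corresponding problem is to compute
\begin{equation}\label{eq:problem}
\sup\left\{\int\exp\Bigl(\alpha\sum_{j=1}^N\abs{f_j}^2\Bigr)\dd:\ f_1,\ldots,f_N\text{ orthonormal in }z\D\right\}
\end{equation}
at the critical exponent, and to find the extremals. Theorem~C and H\"older's inequality reach only $\alpha=1/N$. To our knowledge, the value at $\alpha=1$ was not known for any $N\geq2$, nor has a value been conjectured in print. We solve the problem for every $N$.

\begin{theorem}\label{thm:main}
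Let $N\geq1$, and let $f_1,\ldots,f_N$ be orthonormal in $z\D$. Then
\begin{equation}\label{eq:main}
\int\exp\Bigl(\sum_{j=1}^N\abs{f_j}^2\Bigr)\dd\leq\exp\Bigl(1+\frac12+\cdots+\frac1N\Bigr).
\end{equation}
Equality holds if and only if $\spn\{f_1,\ldots,f_N\}=\spn\{z,\ldots,z^N\}$. For $\alpha>1$, the supremum \eqref{eq:problem} is infinite.
\end{theorem}

The case $N=1$ is the theorem of Frank and Ivanisvili. Our proof does not use Theorems~A, B or~C. It also allows occupation numbers, infinite systems, and a family of norms. For $\kappa>0$, let $\Dk$ be the space $\D$ with the norm
\[
\norm\phi_{\Dk}^2=\Rcal(\phi)+\kappa\norm\phi_2^2,
\qquad\text{and put}\qquad
\omega_j=\frac1{j-1+\kappa}\quad(j\geq1).
\]
Multiplication by $z$ is a unitary map from $\D_1$ onto $z\D$, and it preserves boundary moduli.

\begin{theorem}\label{thm:weighted}
Let $\kappa>0$, and let $(\psi_j)_{j\geq1}$ be orthonormal in $\Dk$. Suppose that $1\geq\gamma_1\geq\gamma_2\geq\cdots\geq0$ and $\sum_j\gamma_j\omega_j<\infty$. Then
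\begin{equation}\label{eq:weighted}
\log\int\exp\Bigl(\sum_{j\geq1}\gamma_j\abs{\psi_j}^2\Bigr)\dd\leq\sum_{j\geq1}\frac{\gamma_j}{j-1+\kappa}.
\end{equation}
Equality holds if and only if $\spn\{\psi_1,\ldots,\psi_N\}=\spn\{1,\ldots,z^{N-1}\}$ for every $N$ with $\gamma_N>\gamma_{N+1}$.
\end{theorem}

The integral in \eqref{eq:problem} depends only on the subspace $E=\spn\{f_1,\ldots,f_N\}$. We denote it by $Z_\alpha(E)$. Our argument applies to all critical points of $Z_\alpha$, in the sense specified in Section~\ref{sec:main-proof}.

\begin{corollary}\label{cor:critical}
Let $0<\alpha\leq1$. An $N$-dimensional subspace of $z\D$ is a critical point of $Z_\alpha$ if and only if it is spanned by monomials.
\end{corollary}

These results come from an identity. Let $\mu$ be a Borel probability measure on $\T$. Its entropy is
\[
\Ent(\mu)=\int\rho\log\rho\dd\quad\text{if }d\mu=\rho\dd,
\]
and $\Ent(\mu)=\infty$ if $\mu$ is not absolutely continuous. We identify a density with its measure. We call $\mu$ a Carleson measure if the form $\int\abs\phi^2d\mu$, defined on polynomials, is bounded on $\Dk$. This property does not depend on $\kappa$. The max--min values of the extended form are
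\begin{equation}\label{eq:maxmin}
\lambda_j(\mu)=\sup_{\substack{E\subset\Dk\\ \dim E=j}}\ \min_{\phi\in E\setminus\{0\}}\frac{\int\abs\phi^2\,d\mu}{\norm\phi_{\Dk}^2},\qquad j\geq1.
\end{equation}
In particular, $\lambda_j(\sigma)=\omega_j$. We denote by $\mu_r$ the Poisson integral of $\mu$ on the circle of radius $r$, regarded as a probability density on $\T$.

\begin{theorem}\label{thm:sum-rule}
Let $\kappa>0$. Every probability measure of finite entropy is a Carleson measure. For every Carleson probability measure $\mu$ and every $j$, the function $r\mapsto\lambda_j(\mu_r)$ is nondecreasing on $[0,1)$, starts at $\omega_j$, and tends to $\lambda_j(\mu)$. Moreover,
\begin{equation}\label{eq:sum-rule}
\sum_{j\geq1}\Bigl(\lambda_j(\mu)-\frac1{j-1+\kappa}\Bigr)=\Ent(\mu).
\end{equation}
Every term on the left is nonnegative, and the two sides may be infinite.
\end{theorem}

Thus a Carleson measure has a density in $L\log L$ exactly when the series in \eqref{eq:sum-rule} converges. Spectral characterizations by sum rules with nonnegative terms go back to Killip and Simon \cite{KS}. A link between regularized traces and entropy was found by Morpurgo \cite{Morpurgo}, who expressed the regularized sum of reciprocal eigenvalues of a conformal metric on the sphere through the logarithmic Hardy--Littlewood--Sobolev functional. The bound $\lambda_j\geq\omega_j$ is of the same type as the inequalities of Hersch, Payne, and Schiffer \cite{HPS}. For $L^2$ densities it also follows from the gap inequalities and trace formulas of G\'erard and Kappeler \cite{GK}. What we add is the exact formula \eqref{eq:sum-rule} and the monotonicity of each term.

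We turn to the applications. Solomyak \cite{Solomyak} bounded the eigenvalues of critical Sobolev quotients by a constant times $j^{-1}\norm\rho_{L\log L}$; see Shargorodsky \cite{Shargorodsky} for the half-Laplacian on the circle. For the quotient \eqref{eq:maxmin}, the sum rule gives an explicit bound with the optimal leading coefficient. For $t\geq0$, define $\Theta(t)\geq1$ by
\[
\Theta(t)-1-\log\Theta(t)=t.
\]
Then $\Theta$ is increasing, $\Theta(0)=1$, and $\Theta(t)\leq1+t+\sqrt{2t}$.

\begin{corollary}\label{cor:eigenvalue}
Let $\kappa=1$. Every probability density $\rho$ of finite entropy satisfies
\[
1\leq j\lambda_j(\rho)\leq\Theta(\Ent(\rho)),\qquad j\geq1.
\]
For every $j\geq1$ and $t>0$, there is a density with $\Ent(\rho)=t$ and $j\lambda_j(\rho)\geq t$.
\end{corollary}

The Benjamin--Ono equation $\partial_tu=\partial_x(\abs{D}u-u^2)$ on $\R$, where $D=-i\partial_x$, has the Lax operator
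\[
L_uf=Df-\Pi_+(uf)
\]
on the Hardy space of the upper half-plane. Here $\Pi_+$ is the projection onto positive frequencies. The negative eigenvalues of $L_u$ correspond to the solitons of the solution, and we denote their number by $\Ncal(u)$. Wu \cite{Wu} proved that $\Ncal(u)$ is finite for suitably decaying $u$; see also \cite{Sun}. We obtain the following quantitative result.

\begin{theorem}\label{thm:solitons}
Let $u\in L^2(\R)$ be nonnegative and nonzero, with $\int_\R u\log(2+\abs x)\,dx<\infty$. Put
\[
M=\frac1{2\pi}\int_\R u\,dx,\qquad p=\frac u{2\pi M},
\]
and
\[
\Fcal(u)=\int_\R p\log p\,dx+\iint_{\R\times\R}p(x)p(y)\log\abs{x-y}\,dx\,dy+\log(2\pi).
\]
Then
\begin{equation}\label{eq:solitons}
\lceil M\rceil\leq\Ncal(u)\leq\bigl\lceil M\,\Theta(\Fcal(u))\bigr\rceil .
\end{equation}
\end{theorem}

The quantity $\Fcal(u)$ is the deficit in the logarithmic Hardy--Littlewood--Sobolev inequality of Carlen and Loss \cite{CarlenLoss} and Beckner \cite{Beckner}. It is nonnegative and invariant under translations and dilations. It vanishes for the Lorentzians $u=2Ma/(a^2+(x-x_0)^2)$, $a>0$, so the two bounds in \eqref{eq:solitons} coincide for these potentials and every $M>0$. The lower bound is suggested by the trace formulas of Kaup and Matsuno \cite{KM}. The main content of the theorem is the upper bound.

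\subsection{Main steps of the proof}
Our starting point is the method of Chen and Lu \cite{ChenLu} for the sharp Moser--Onofri inequality on the CR sphere under zero-moment constraints. They write the density as $\abs h^2$ with $h$ holomorphic and regard its moments as inner products with the backward shifts of $h$. They then compare a summation identity for these shifts with an identity obtained from the Euler--Lagrange equation. In one variable the summation identity reads
\[
\sum_{k\geq1}\norm{S^{*k}h}_2^2=\Rcal(h).
\]
The zero-moment condition supplies test vectors orthogonal to $h$, and this improves their constant. Li and Sun \cite{LiSun} treated higher moments by a Hardy space projection estimate. Related estimates for Hankel operators were used in \cite{GG,GL}.

There is no moment constraint in our problem, and the orthogonality comes instead from an eigenvalue equation. Let $\rho=\abs h^2$ be smooth and positive, and let $\phi_j$ be the normalized eigenfunctions associated with \eqref{eq:maxmin}. The functions $g_j=\lambda_j^{-1/2}h\phi_j$ form a complete orthonormal system in $H^2$. We prove in Propositions~\ref{prop:identity} and~\ref{prop:parseval} that
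\[
\frac12\int\rho\,\Lambda\abs{\phi_j}^2\dd=\sum_{k\geq1}\abs{\ip{S^{*k}h}{g_j}}^2,
\]
where $\Lambda$ is the half-Laplacian on $\T$. Each of these numbers is nonnegative. By Parseval's identity, their sum is $\Rcal(h)=\frac12\int\rho\,\Lambda\log\rho\dd$.

We next let $\rho$ evolve by the Poisson semigroup. The two integrals above are then the derivatives of $\lambda_j$ and of the entropy, up to the same factor. Integration proves Theorem~\ref{thm:sum-rule}. For earlier uses of monotone deformations in sharp inequalities and in Steklov problems, see \cite{CCL,JS}.

Finally, we discard the terms with $j>N$ in the sum rule. Ky Fan's principle and entropy duality turn the resulting inequality into \eqref{eq:main}. If equality holds, all eigenfunctions of high index are multiples of finite Blaschke products. Comparing two consecutive degrees shows that the density is constant. The same comparison classifies the critical points. For Theorem~\ref{thm:solitons}, we apply the Cayley transform and let $\kappa\downarrow0$. The first term of the sum rule then produces the logarithmic interaction in $\Fcal(u)$.

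\subsection{Organization}
Section~\ref{sec:prelim} collects the facts we need about the Hardy space, entropy, and max--min values. Section~\ref{sec:identity} contains the moment identity. We prove the sum rule and study its degenerate case in Section~\ref{sec:sum-rule}. Section~\ref{sec:main-proof} is devoted to Theorems~\ref{thm:main} and~\ref{thm:weighted} and Corollary~\ref{cor:critical}. The two applications are proved in Section~\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}
In this section, we fix the notation and record an approximation lemma that reduces the sum rule to smooth positive densities. The parameter $\kappa>0$ is fixed unless stated otherwise.

\subsection{Hardy-space formulas}
We write $\ip uv=\int\bar uv\dd$ and $\hat u(k)=\ip{z^k}u$. Let $\Pi$ be the orthogonal projection of $L^2(\T)$ onto $H^2$. Define
\[
Rz^k=kz^k,\qquad\Lambda z^k=\abs kz^k\qquad(k\in\mathbb Z).
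\]
Thus $R=-i\partial_\theta$ is a derivation, and $R\bar u=-\overline{Ru}$. The operator $\Lambda$ is symmetric, and $\Lambda w$ is the outer normal derivative of the harmonic extension of a smooth function $w$.

Let $S$ be multiplication by $z$ on $H^2$. Since $\norm{S^{*k}h}_2^2=\sum_{m\geq k}\abs{\hat h(m)}^2$, we have
\begin{equation}\label{eq:shift-sum}
\sum_{k\geq1}\norm{S^{*k}h}_2^2=\Rcal(h),\qquad h\in\D.
\end{equation}
This is the one-variable form of the summation identity in \cite{ChenLu}.

For a smooth positive density $\rho$, put
\begin{equation}\label{eq:outer}
\ell=\Pi\log\rho-\frac12\int\log\rho\dd,\qquad h=e^\ell .
\end{equation}
Then $h$ and $1/h$ are holomorphic in $\Disc$ and smooth on its closure, and $\abs h^2=\rho$ on $\T$. Since $\Lambda\log\rho=2\Rea R\ell$ and $\rho R\ell=\bar hRh$,
\begin{equation}\label{eq:fisher}
\frac12\int\rho\,\Lambda\log\rho\dd=\Rcal(h).
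\end{equation}

\subsection{Entropy and the Poisson semigroup}
We use the variational formula \cite[Lemma~6.2.13]{DZ}
\begin{equation}\label{eq:DV}
\Ent(\mu)=\sup_{F\in C(\T;\R)}\left(\int F\,d\mu-\log\int e^F\dd\right).
\end{equation}
The Poisson kernel $P_a(z)=(1-\abs a^2)/\abs{z-a}^2$, $a\in\Disc$, satisfies
\begin{equation}\label{eq:poisson-entropy}
\Ent(P_a)=-\log(1-\abs a^2).
\end{equation}
The functions $P_a$ with distinct $a$ are linearly independent, because $\hat P_a(k)=\bar a^k$ for $k\geq0$.

For $0\leq r<1$, the density $\mu_r=\sum_{k\in\mathbb Z}r^{\abs k}\hat\mu(k)z^k$ is smooth and positive. It depends real analytically on $r$, with values in $C(\T)$, and
\begin{equation}\label{eq:flow}
\mu_0=1,\qquad r\,\partial_r\mu_r=\Lambda\mu_r .
\end{equation}
It is an average of rotations of $\mu$, and it converges weakly to $\mu$ as $r\uparrow1$.

\subsection{Max--min values}
For a probability measure $\mu$, define
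\[
\Sigma_N(\mu)=\sup\left\{\sum_{j=1}^N\int\abs{p_j}^2d\mu:\ p_1,\ldots,p_N\text{ are polynomials, orthonormal in }\Dk\right\}.
\]
Thus $\mu$ is a Carleson measure exactly when $\Sigma_1(\mu)<\infty$. In that case its form is represented by a bounded nonnegative operator $K_\mu$ on $\Dk$. If $d\mu=\rho\dd$, the extended form equals $\int\rho\abs\phi^2\dd$ on all of $\Dk$, since a convergent sequence in $\Dk$ has an almost everywhere convergent subsequence. Ky Fan's principle and the density of polynomials give
\begin{equation}\label{eq:KyFan}
\sum_{j=1}^N\int\abs{\psi_j}^2d\mu\leq\Sigma_N(\mu)=\sum_{j=1}^N\lambda_j(\mu)
\end{equation}
for every orthonormal system $(\psi_j)$ in $\Dk$. For bounded densities we also have
\begin{equation}\label{eq:lipschitz}
\abs{\lambda_j(\rho)-\lambda_j(\tilde\rho)}\leq\norm{K_\rho-K_{\tilde\rho}}\leq\kappa^{-1}\norm{\rho-\tilde\rho}_\infty .
\end{equation}

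\begin{lemma}\label{lem:approximation}
For every probability measure $\mu$ and every $N$,
\[
\lim_{r\uparrow1}\Ent(\mu_r)=\Ent(\mu),\qquad\lim_{r\uparrow1}\Sigma_N(\mu_r)=\Sigma_N(\mu)
\]
in $[0,\infty]$. If $\mu$ is a Carleson measure, then $\lambda_j(\mu_r)\to\lambda_j(\mu)$ for every $j$.
\end{lemma}
\begin{proof}
Let $\Phi$ be either $\Ent$ or $\Sigma_N$. It is invariant under rotations and is a supremum of weakly continuous affine functionals. Since $\mu_r$ is an average of rotations of $\mu$, we have $\Phi(\mu_r)\leq\Phi(\mu)$. Weak convergence gives $\liminf_{r\uparrow1}\Phi(\mu_r)\geq\Phi(\mu)$. The last assertion follows from $\lambda_j=\Sigma_j-\Sigma_{j-1}$, with $\Sigma_0=0$.
\end{proof}

\section{The eigenvalue equation and the moment identity}\label{sec:identity}
In this section, $\rho$ is a smooth positive probability density and $h$ is given by \eqref{eq:outer}. We derive an identity for a single eigenfunction and then sum it by means of \eqref{eq:shift-sum}.

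The operator $K_\rho\phi=(R+\kappa)^{-1}\Pi(\rho\phi)$ is compact, positive, and injective on $\Dk$. Hence $\Dk$ has an orthonormal basis $(\phi_j)_{j\geq1}$ of eigenfunctions, with eigenvalues $\lambda_j=\lambda_j(\rho)>0$. Each eigenpair satisfies
\begin{equation}\label{eq:eigen}
\Pi(\rho\phi)=\lambda(R+\kappa)\phi .
\end{equation}
If $\phi$ lies in the Sobolev space $W^{s,2}(\T)$, then \eqref{eq:eigen} places it in $W^{s+1,2}(\T)$. Therefore $\phi$ is smooth, and we may write
\begin{equation}\label{eq:q}
\rho\phi=\lambda(R+\kappa)\phi+\bar q,
\end{equation}
where $q\in zH^2$ is smooth.

\begin{proposition}\label{prop:identity}
Let $\phi\neq0$ solve \eqref{eq:eigen}, and let $q$ be as in \eqref{eq:q}. Then
\begin{equation}\label{eq:pointwise}
\lambda\,\Lambda\abs\phi^2=2\Rea(q\phi)\quad\text{on }\T,
\end{equation}
and
\begin{equation}\label{eq:integrated}
\lambda\int\rho\,\Lambda\abs\phi^2\dd=2\norm q_2^2 .
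\end{equation}
Moreover, $\phi$ has no zero on $\T$, and the eigenvalue $\lambda$ is simple.
\end{proposition}
\begin{proof}
Multiplying \eqref{eq:q} by $\bar\phi$ gives
\[
(\rho-\lambda\kappa)\abs\phi^2=\lambda\bar\phi R\phi+\overline{q\phi}.
\]
The left side is real. We subtract the conjugate equation and use $R\abs\phi^2=\bar\phi R\phi-\phi\overline{R\phi}$ to obtain
\[
\lambda R\abs\phi^2=q\phi-\overline{q\phi}.
\]
The function $q\phi$ has only positive frequencies. Replacing $R$ by $\Lambda$ therefore changes the sign of the second term on the right and leaves the first unchanged. This proves \eqref{eq:pointwise}.

Next, $q\,(R+\kappa)\phi$ belongs to $zH^2$ and so has mean zero. Multiplying \eqref{eq:q} by $q$ and integrating, we find $\int\rho q\phi\dd=\norm q_2^2$. Together with \eqref{eq:pointwise}, this is \eqref{eq:integrated}.

Suppose that $\phi(\zeta)=0$ at some $\zeta\in\T$. The harmonic extension of $\abs\phi^2$ is positive in $\Disc$ and vanishes at $\zeta$. Hopf's lemma gives $(\Lambda\abs\phi^2)(\zeta)<0$, whereas \eqref{eq:pointwise} gives the value zero. Hence $\phi$ has no zero on $\T$. An eigenspace of dimension at least two would contain a nonzero function vanishing at $1$, so $\lambda$ is simple.
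\end{proof}

The simplicity of the spectrum is also known from the theory of the Benjamin--Ono Lax operator \cite{GK}. Let $q_j$ correspond to $\phi_j$ in \eqref{eq:q}, and define
\begin{equation}\label{eq:mj}
m_j(\rho)=\frac12\int\rho\,\Lambda\abs{\phi_j}^2\dd=\frac{\norm{q_j}_2^2}{\lambda_j}\geq0 .
\end{equation}

\begin{proposition}\label{prop:parseval}
The functions $g_j=\lambda_j^{-1/2}h\phi_j$ form an orthonormal basis of $H^2$, and
\begin{equation}\label{eq:mj-shift}
m_j(\rho)=\sum_{k\geq1}\abs{\ip{S^{*k}h}{g_j}}^2 .
\end{equation}
Consequently,
\begin{equation}\label{eq:parseval}
\sum_{j\geq1}m_j(\rho)=\frac12\int\rho\,\Lambda\log\rho\dd .
\end{equation}
\end{proposition}
\begin{proof}
We have
\[
\ip{h\phi_i}{h\phi_j}=\int\rho\,\overline{\phi_i}\phi_j\dd=\ip{\phi_i}{K_\rho\phi_j}_{\Dk},
\]
which equals $\lambda_j$ if $i=j$ and zero otherwise. The span of the $\phi_j$ is dense in $\Dk$, hence in $H^2$. Multiplication by $h$ is invertible on $H^2$. This proves the first assertion.

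For $k\geq1$, equation \eqref{eq:q} gives
\[
\ip{S^{*k}h}{h\phi_j}=\ip h{z^kh\phi_j}=\int z^k\rho\phi_j\dd=\int z^k\overline{q_j}\dd=\overline{\hat q_j(k)}.
\]
Summing the squared moduli and dividing by $\lambda_j$ proves \eqref{eq:mj-shift}. All terms are nonnegative, so we may exchange the sums over $j$ and $k$. Parseval's identity and \eqref{eq:shift-sum} yield
\[
\sum_{j\geq1}m_j(\rho)=\sum_{k\geq1}\norm{S^{*k}h}_2^2=\Rcal(h).
\]
Now \eqref{eq:parseval} follows from \eqref{eq:fisher}.
\end{proof}

\section{The entropy sum rule and its degenerate case}\label{sec:sum-rule}
In this section, we integrate \eqref{eq:parseval} along the Poisson semigroup. We then determine the densities for which only finitely many of the numbers $m_j$ are nonzero. We write
\[
\delta_j(\mu)=\lambda_j(\mu)-\omega_j .
\]

\begin{proof}[Proof of Theorem~\ref{thm:sum-rule}]
Let $\mu$ be any probability measure. The operators $K_{\mu_r}$ form a real analytic self-adjoint family for $0<r<1$. Their eigenvalues are simple by Proposition~\ref{prop:identity} and continuous on $[0,1)$ by \eqref{eq:lipschitz}. By the perturbation theory of simple eigenvalues \cite[Chapter~VII]{Kato}, each $\lambda_j(\mu_r)$ is analytic on $(0,1)$, with derivative $\int(\partial_r\mu_r)\abs{\phi_j}^2\dd$. Here $\phi_j$ is the normalized eigenfunction for $\mu_r$. Using \eqref{eq:flow} and the symmetry of $\Lambda$, we obtain
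\[
r\frac d{dr}\lambda_j(\mu_r)=\int\mu_r\,\Lambda\abs{\phi_j}^2\dd=2m_j(\mu_r)\geq0.
\]
Since $\lambda_j(\mu_0)=\omega_j$, it follows that
\begin{equation}\label{eq:delta-integral}
\delta_j(\mu_r)=2\int_0^rm_j(\mu_t)\,\frac{dt}t,\qquad0\leq r<1.
\end{equation}
Similarly, because $\Lambda\mu_r$ has mean zero, \eqref{eq:parseval} gives
\[
r\frac d{dr}\Ent(\mu_r)=\int\mu_r\,\Lambda\log\mu_r\dd=2\sum_{j\geq1}m_j(\mu_r).
\]
We integrate from $0$ to $r$ and use $\Ent(\mu_0)=0$. By Tonelli's theorem and \eqref{eq:delta-integral},
\begin{equation}\label{eq:smooth-sum-rule}
\sum_{j\geq1}\delta_j(\mu_r)=\Ent(\mu_r),\qquad0\leq r<1.
\end{equation}

Suppose that $\Ent(\mu)<\infty$. Keeping only the first term in \eqref{eq:smooth-sum-rule} and applying Lemma~\ref{lem:approximation}, we get $\Sigma_1(\mu)\leq\omega_1+\Ent(\mu)$. Thus $\mu$ is a Carleson measure.

Now let $\mu$ be any Carleson probability measure. By \eqref{eq:delta-integral} and Lemma~\ref{lem:approximation}, the nonnegative numbers $\delta_j(\mu_r)$ increase to $\delta_j(\mu)$ as $r\uparrow1$, and $\Ent(\mu_r)\to\Ent(\mu)$. Monotone convergence in \eqref{eq:smooth-sum-rule} proves \eqref{eq:sum-rule}.
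\end{proof}

The next proposition will settle both the equality cases and the classification of critical points.

\begin{proposition}\label{prop:rigidity}
Let $\rho$ be a smooth positive probability density. If $m_j(\rho)=0$ for all sufficiently large $j$, then $\rho\equiv1$.
\end{proposition}
\begin{proof}
Let $j$ be large. By \eqref{eq:mj}, $q_j=0$. Then \eqref{eq:pointwise} shows that $\abs{\phi_j}$ is constant on $\T$. As $\phi_j$ is continuous on the closed disc, it is a constant multiple of a finite Blaschke product. Let $n_j(a)$ be the multiplicity of its zero at $a\in\Disc$, and let $d_j=\sum_an_j(a)$ be its degree. On $\T$ we have $R\phi_j/\phi_j=\sum_an_j(a)P_a$. Dividing \eqref{eq:q} by $\lambda_j\phi_j$ and taking the mean shows that $1/\lambda_j=\kappa+d_j$. Hence
\begin{equation}\label{eq:blaschke}
(\kappa+d_j)\rho=\kappa P_0+\sum_an_j(a)P_a .
\end{equation}

The eigenvalues are simple, so the integers $d_j$ are strictly increasing for large $j$. The inequality $\lambda_j\geq\omega_j$ gives $d_j\leq j-1$. Thus $d_j-j$ is eventually nondecreasing and is bounded above. It follows that $d_{j+1}=d_j+1$ for all large $j$. Subtracting two consecutive instances of \eqref{eq:blaschke}, we find
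\[
\rho=\sum_a\bigl(n_{j+1}(a)-n_j(a)\bigr)P_a .
\]
So the coefficients of $\rho$ with respect to the linearly independent functions $P_a$ are integers. By \eqref{eq:blaschke}, these coefficients are nonnegative, their sum is one, and the coefficient of $P_0$ is positive. Therefore $\rho=P_0=1$.
\end{proof}

\section{Proof of the Chang--Marshall inequality for orthonormal systems}\label{sec:main-proof}
In this section, we deduce the sharp inequalities from the sum rule and then classify the critical points.

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Put $W=\sum_j\gamma_j\abs{\psi_j}^2$ and $\Gamma=\sum_j\gamma_j\omega_j$. Since $\sum_j\omega_j=\infty$, the hypotheses imply that $\gamma_j\to0$.

For a Carleson probability measure $\mu$, let
\[
\Delta_N(\mu)=\sum_{j=1}^N\Bigl(\lambda_j(\mu)-\int\abs{\psi_j}^2d\mu\Bigr).
\]
These numbers are nonnegative by \eqref{eq:KyFan}. Summation by parts gives, for every $n$,
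\begin{equation}\label{eq:abel}
\sum_{j=1}^n\gamma_j\Bigl(\lambda_j(\mu)-\int\abs{\psi_j}^2d\mu\Bigr)
=\sum_{N=1}^{n-1}(\gamma_N-\gamma_{N+1})\Delta_N(\mu)+\gamma_n\Delta_n(\mu)\geq0 .
\end{equation}
Hence every bounded probability density $\rho$ satisfies
\begin{equation}\label{eq:W-bound}
\int W\rho\dd\leq\sum_j\gamma_j\lambda_j(\rho)=\Gamma+\sum_j\gamma_j\delta_j(\rho).
\end{equation}

We apply this to a truncation of the exponential density. For $T>0$, define
\[
W^T=\min\{W,T\},\qquad Z^T=\int e^{W^T}\dd,\qquad\rho^T=\frac{e^{W^T}}{Z^T}.
\]
Then $\log Z^T=\int W^T\rho^T\dd-\Ent(\rho^T)$. By \eqref{eq:W-bound} and the sum rule \eqref{eq:sum-rule},
\begin{equation}\label{eq:remainder}
\log Z^T\leq\Gamma-\sum_j(1-\gamma_j)\,\delta_j(\rho^T)\leq\Gamma .
\end{equation}
Monotone convergence as $T\to\infty$ shows that $Z=\int e^W\dd\leq e^\Gamma$. This is \eqref{eq:weighted}.

Suppose now that $\log Z=\Gamma$, and put $\rho=e^W/Z$. Then $\rho^T\to\rho$ in $L^1$, so $(\rho^T)_r\to\rho_r$ uniformly for each $r<1$. If $\gamma_j<1$, then \eqref{eq:remainder} gives $\delta_j(\rho^T)\to0$. By the monotonicity in Theorem~\ref{thm:sum-rule} and by \eqref{eq:lipschitz},
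\[
0\leq\delta_j(\rho_r)=\lim_{T\to\infty}\delta_j\bigl((\rho^T)_r\bigr)\leq\lim_{T\to\infty}\delta_j(\rho^T)=0 .
\]
Thus $\delta_j(\rho_r)=0$ for every $r<1$ and every $j$ with $\gamma_j<1$. Differentiating in $r$ gives $m_j(\rho_{1/2})=0$ for all such $j$, hence for all large $j$. Proposition~\ref{prop:rigidity} shows that $\rho_{1/2}=1$. Comparing Fourier coefficients, we obtain $\rho=1$, and therefore $W=\Gamma$ almost everywhere.

In particular, $\int W\dd=\Gamma$. For $\mu=\sigma$, the left side of \eqref{eq:abel} then tends to zero as $n\to\infty$. Hence $\Delta_N(\sigma)=0$ whenever $\gamma_N>\gamma_{N+1}$. Fix such an $N$. The functions $e_k=\omega_k^{1/2}z^{k-1}$, $k\geq1$, form an orthonormal basis of $\Dk$. Let $t_k\in[0,1]$ be the squared norm of the projection of $e_k$ onto $\spn\{\psi_1,\ldots,\psi_N\}$. Then
\[
\sum_kt_k=N,\qquad\sum_k\omega_kt_k=\sum_{j=1}^N\norm{\psi_j}_2^2=\sum_{k=1}^N\omega_k .
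\]
The sequence $(\omega_k)$ is strictly decreasing, so $t_1=\cdots=t_N=1$. This is the asserted condition on the span.

Conversely, assume that condition. Whenever $\gamma_N>\gamma_{N+1}$, we have
\[
\sum_{j\leq N}\abs{\psi_j}^2=\sum_{j\leq N}\abs{e_j}^2=\sum_{j\leq N}\omega_j\quad\text{on }\T.
\]
Since $\gamma_j\to0$, it follows that $W=\sum_N(\gamma_N-\gamma_{N+1})\sum_{j\leq N}\abs{\psi_j}^2=\Gamma$. Hence equality holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\kappa=1$, and extend $f_1/z,\ldots,f_N/z$ to an infinite orthonormal system in $\D_1$. Theorem~\ref{thm:weighted}, with $\gamma_j=1$ for $j\leq N$ and $\gamma_j=0$ for $j>N$, gives \eqref{eq:main} and its equality cases.

To see that the exponent cannot be increased, we use Beurling's functions. For $0<a<1$, put
\begin{equation}\label{eq:beurling}
b_a(z)=-\log(1-az),\qquad L=-\log(1-a^2).
\end{equation}
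Then $\Rcal(b_a)=b_a(a)=\Ent(P_a)=L$, by \eqref{eq:poisson-entropy}. Subharmonicity gives
\begin{equation}\label{eq:beurling-lower}
\int P_a\abs{b_a}^2\dd\geq\abs{b_a(a)}^2=L^2 .
\end{equation}
Choose an orthonormal system with $f_1=L^{-1/2}b_a$. By \eqref{eq:DV},
\[
\log\int e^{\alpha\abs{f_1}^2}\dd\geq\alpha\int P_a\abs{f_1}^2\dd-\Ent(P_a)\geq(\alpha-1)L .
\]
For $\alpha>1$, the right side tends to infinity as $a\uparrow1$.
\end{proof}

We now define critical points. Every $f\in\D$ is the sum of a polynomial and an element of $z\D$ of arbitrarily small norm. Theorem~\ref{thm:main} with $N=1$ therefore implies
\begin{equation}\label{eq:all-p}
e^{\abs f^2}\in L^s(\T)\qquad\text{for every }s<\infty .
\end{equation}
Let $E\subset z\D$ have an orthonormal basis $f_1,\ldots,f_N$, and let $g\in z\D$ be a unit vector orthogonal to $E$. Replacing one $f_i$ by $f_i\cos t+g\sin t$ defines a curve of subspaces. By \eqref{eq:all-p}, $Z_\alpha$ may be differentiated under the integral sign along this curve. We call $E$ a \emph{critical point} of $Z_\alpha$ if all these derivatives vanish at $t=0$. Applying the definition to $g$ and to $ig$, we see that it is equivalent to the Euler--Lagrange equation
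\begin{equation}\label{eq:EL}
\int\rho\,\bar gf\dd=0\quad(f\in E,\ g\in E^\perp),\qquad
\rho=\frac{\exp\bigl(\alpha\sum_i\abs{f_i}^2\bigr)}{Z_\alpha(E)} .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:critical}]
If $E$ is spanned by monomials, then $\rho=1$ and \eqref{eq:EL} holds.

Conversely, assume \eqref{eq:EL} and take $\kappa=1$. By \eqref{eq:all-p}, $\rho$ has finite entropy, so $K_\rho$ is bounded. Equation \eqref{eq:EL} says that the subspace $z^{-1}E$ of $\D_1$ is invariant under $K_\rho$. It therefore has an orthonormal basis $\psi_1,\ldots,\psi_N$ of eigenfunctions, and their eigenvalues are positive because $\rho>0$. We have
\begin{equation}\label{eq:log-rho}
\log\rho=\alpha\sum_{i=1}^N\abs{\psi_i}^2-\log Z_\alpha(E).
\end{equation}

We first check smoothness. By \eqref{eq:all-p}, $\rho\psi_i\in L^2$. Hence \eqref{eq:eigen} gives $\psi_i\in W^{1,2}(\T)$. For an integer $s\geq1$, the space $W^{s,2}(\T)$ is an algebra and is preserved by the exponential function. If all the $\psi_i$ belong to it, then so does $\rho\psi_i$, and \eqref{eq:eigen} gives $\psi_i\in W^{s+1,2}(\T)$. Thus $\rho$ is smooth and positive.

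The results of Section~\ref{sec:identity} now apply. Up to unimodular factors, the $\psi_i$ are the functions $\phi_j$ with $j$ in some set $J$ of $N$ indices. Inserting \eqref{eq:log-rho} into \eqref{eq:parseval}, we obtain
\[
\sum_{j\geq1}m_j(\rho)=\alpha\sum_{j\in J}m_j(\rho).
\]
Since $\alpha\leq1$ and all terms are nonnegative, $m_j(\rho)=0$ for $j\notin J$. Proposition~\ref{prop:rigidity} gives $\rho=1$. The eigenfunctions for this density are multiples of monomials, so $E$ is spanned by monomials.
\end{proof}

\section{Proof of the eigenvalue and soliton bounds}\label{sec:applications}
In this section, we use the monotonicity of $\lambda_j$ in $j$ to extract bounds for single eigenvalues from the sum rule. Let $n\geq1$ be an integer and $y>0$. If $ny\geq1$, then
\begin{equation}\label{eq:comparison}
\sum_{i=1}^n\Bigl(y-\frac1i\Bigr)_+\geq\int_{1/y}^n\Bigl(y-\frac1t\Bigr)dt=ny-1-\log(ny),
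\end{equation}
because $t\mapsto(y-1/t)_+$ is nondecreasing.

\begin{proof}[Proof of Corollary~\ref{cor:eigenvalue}]
The lower bound is contained in Theorem~\ref{thm:sum-rule}. Put $y=\lambda_j(\rho)$. For $i\leq j$, we have $\lambda_i(\rho)\geq y$ and $\delta_i(\rho)\geq0$, so $\delta_i(\rho)\geq(y-1/i)_+$. By \eqref{eq:sum-rule} and \eqref{eq:comparison},
\[
jy-1-\log(jy)\leq\Ent(\rho).
\]
This is the upper bound.

For the last assertion, choose $a$ in \eqref{eq:beurling} so that $L=t$, and let $\rho(z)=P_a(z^j)$. Then $\Ent(\rho)=t$. Consider the functions
\[
F_l(z)=z^{-l}b_a(z^j)\in z\D,\qquad0\leq l<j.
\]
Their frequencies lie in distinct residue classes modulo $j$. Hence they are mutually orthogonal both in $z\D$ and in $L^2(\rho\dd)$. We have $\Rcal(F_l)\leq jt$, and \eqref{eq:beurling-lower} gives $\int\rho\abs{F_l}^2\dd\geq t^2$. Testing \eqref{eq:maxmin} with the span of the functions $F_l/z$, we conclude that $\lambda_j(\rho)\geq t/j$.
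\end{proof}

For $u\in L^2(\R)$ real, $L_u$ is self-adjoint and bounded below, with essential spectrum $[0,\infty)$; see \cite{Wu,Sun}. Its form domain is the space $H^{1/2}_+$ of functions in $H^{1/2}(\R)$ with nonnegative frequencies. Thus $\Ncal(u)$ is the supremum of the dimensions of the subspaces of $H^{1/2}_+$ on which the form
\[
Q(f)=\int_\R\bar f\,Df\,dx-\int_\R u\abs f^2\,dx
\]
is negative definite. Since $\kappa$ will now vary, we write $\lambda_j^\kappa$ and $\delta_j^\kappa$.

\begin{proof}[Proof of Theorem~\ref{thm:solitons}]
We first transfer the problem to the circle. Let $z=(x-i)/(x+i)$, so that $d\sigma=dx/(\pi(1+x^2))$, and put
\[
\rho(z)=\pi(1+x^2)p(x).
\]
Then $\rho\dd$ corresponds to $p\,dx$, and
\[
\Ent(\rho)=\int_\R p\log p\,dx+\log\pi+\int_\R p\log(1+x^2)\,dx .
\]
The hypotheses on $u$ show that $\Ent(\rho)<\infty$. We also use the classical formula for the logarithmic energy \cite[Section~2.4]{Primer},
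\[
I(\rho):=-\iint\log\abs{z-\zeta}\,\rho(z)\rho(\zeta)\,d\sigma_z\,d\sigma_\zeta=\sum_{k\geq1}\frac{\abs{\hat\rho(k)}^2}k .
\]

We claim that
\begin{equation}\label{eq:first-term}
\liminf_{\kappa\downarrow0}\delta_1^\kappa(\rho)\geq I(\rho).
\end{equation}
Fix $K$, and put $v=\sum_{k=1}^Kk^{-1}\hat\rho(k)z^k$ and $I_K=\sum_{k=1}^Kk^{-1}\abs{\hat\rho(k)}^2$. Then $\Rcal(v)=\int\rho v\dd=I_K$. Testing with $1+\kappa v$ gives
\[
\lambda_1^\kappa(\rho)\geq\frac{1+2\kappa I_K}{\kappa\bigl(1+\kappa I_K+\kappa^2\norm v_2^2\bigr)}=\frac1\kappa+I_K+O(\kappa).
\]
Letting $\kappa\downarrow0$ and then $K\to\infty$ proves \eqref{eq:first-term}. The sum rule now shows that $I(\rho)\leq\Ent(\rho)<\infty$. If $z$ and $\zeta$ correspond to $x$ and $x'$, then
\[
\abs{z-\zeta}=\frac{2\abs{x-x'}}{\sqrt{(1+x^2)(1+x'^2)}}.
\]
It follows that the integrals defining $\Fcal(u)$ converge absolutely and that
\begin{equation}\label{eq:F-circle}
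\Fcal(u)=\Ent(\rho)-I(\rho)\geq0 .
\end{equation}

Next let $f\in H^{1/2}_+$, and define $\phi(z)=f(x)$. By Plancherel's theorem, $\int_\R\bar fDf\,dx$ is twice the integral of $\abs{f'}^2$ over the upper half-plane. The latter integral is conformally invariant. Hence $\phi\in\D$, and
\begin{equation}\label{eq:form-circle}
\frac1{2\pi}Q(f)=\Rcal(\phi)-M\int\rho\abs\phi^2\dd .
\end{equation}
The right side is a continuous form on $\D$, by Theorem~\ref{thm:sum-rule}. The functions $\phi$ obtained in this way include all polynomials vanishing at $z=1$. These are dense in $\D$, since evaluation at $1$ is unbounded. Therefore the form \eqref{eq:form-circle} has the same negative index on $\D$ as $Q$ has on $H^{1/2}_+$. On a finite-dimensional subspace, negative definiteness persists after adding $\kappa\norm\phi_2^2$ with $\kappa$ small. We conclude that
\begin{equation}\label{eq:count}
\Ncal(u)\geq j\quad\Longleftrightarrow\quad M\lambda_j^\kappa(\rho)>1\text{ for some }\kappa>0 .
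\end{equation}

For the lower bound, take $j=\lceil M\rceil$. Then $j-1<M$, so
\[
M\lambda_j^\kappa(\rho)\geq\frac M{j-1+\kappa}>1
\]
for small $\kappa$. By \eqref{eq:count}, $\Ncal(u)\geq\lceil M\rceil$.

For the upper bound, let $n\geq0$ be an integer with $\Ncal(u)\geq n+1$. We show that
\begin{equation}\label{eq:n-bound}
n<M\,\Theta(\Fcal(u)).
\end{equation}
This is clear if $n<M$, so assume $n\geq M$. The numbers $\lambda_j^\kappa$ increase as $\kappa$ decreases. By \eqref{eq:count}, there is $y>1/M$ such that $\lambda_{n+1}^\kappa(\rho)\geq y$ for all small $\kappa$. The first $n+1$ terms of the sum rule give
\[
\Ent(\rho)\geq\delta_1^\kappa(\rho)+\sum_{i=1}^n\Bigl(y-\frac1{i+\kappa}\Bigr)_+ .
\]
Let $\kappa\downarrow0$. Using \eqref{eq:first-term}, \eqref{eq:F-circle}, and \eqref{eq:comparison}, we obtain
\[
\Fcal(u)\geq ny-1-\log(ny).
\]
Hence $n/M<ny\leq\Theta(\Fcal(u))$, which proves \eqref{eq:n-bound}. Thus $n+1\leq\lceil M\,\Theta(\Fcal(u))\rceil$, and \eqref{eq:solitons} follows.
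\end{proof}

\begin{remark}
For $j=1$, the sum rule gives $\lambda_1(\rho)\leq1+\Ent(\rho)$ when $\kappa=1$. We do not know whether $\Theta(t)$ can be replaced by $1+t$ for every $j$ in Corollary~\ref{cor:eigenvalue}, or in Theorem~\ref{thm:solitons}. The difference between the two functions is $\log\Theta(t)$.
\end{remark}

\end{document}
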